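\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{defi*}{Definition}
\newtheorem*{rmk*}{Remark}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BH}{\mathbb H}
\newcommand{\BP}{\mathbb P}
\newcommand{\BE}{\mathbb E}
\newcommand{\CA}{\mathcal A}
\newcommand{\CP}{\mathcal P}
\newcommand{\CT}{\mathcal T}
\newcommand{\CM}{\mathcal M}
\newcommand{\FC}{\mathfrak c}
\newcommand{\FB}{\mathfrak b}
\newcommand{\FM}{\mathfrak m_{\mathrm{Thu}}}
\newcommand{\D}{\partial}
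\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\thin}{thin}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Large genus asymptotics of the Mirzakhani function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a factor subexponential in the genus $g$, the Thurston volume of the unit ball of the length function of a large hyperbolic surface. It is $(3/\pi^2)^{2g-2}/(6g-6)!$ along every sequence of surfaces, random or not, which converges locally to the hyperbolic plane and has systole bounded below. We also show that Mirzakhani's polynomial count of simple multicurves holds to the same precision as soon as the length is large compared with the genus. Combined with the known asymptotics of frequencies, this gives the growth rate of the number of curves of a given local type on an individual surface.
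\end{abstract}

\maketitle

\section{Introduction}

Our goal in this paper is to count curves on an individual hyperbolic surface of large genus. Surfaces will be closed, connected and oriented, and curves are taken up to free homotopy. We start from a theorem of Mirzakhani \cite{Mir08,Mir16}, in the form given to it in \cite{RS,ES}: if $\gamma_0$ is a curve on a hyperbolic surface $X$ of genus $g$, then
\begin{equation}\label{eq count}
\lim_{L\to\infty}\frac{\#\{\gamma\in\Map(X)\cdot\gamma_0:\ \ell_X(\gamma)\le L\}}{L^{6g-6}}=\FC(X)\,\frac{\FC_g(\gamma_0)}{\FB_g}.
\end{equation}
The frequency $\FC_g(\gamma_0)$ and the normalizing constant $\FB_g$ are topological. The geometry enters only through the \emph{Mirzakhani function}
\[
\FC(X)=\FM\big(\{\lambda\in\mathcal{ML}(X):\ \ell_X(\lambda)\le 1\}\big)=\lim_{L\to\infty}\frac{N_X(L)}{L^{6g-6}},
\]
often denoted by $B(X)$. Here $\FM$ is the Thurston measure and $N_X(L)$ is the number of simple integral multicurves of length at most $L$.

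Much is known about the topological factor when $g\to\infty$. Simple curves were treated by Delecroix--Goujard--Zograf--Zorich \cite{DGZZ1,DGZZ2} and Aggarwal \cite{Agg}, and curves of any fixed local type by Liu--Rafi--Souto--Trin \cite{LRST}. These results compare one kind of curve with another, and $\FC(X)$ cancels in such comparisons. They do not say how many curves a given surface has, nor how large $L$ must be for the polynomial regime to begin. These are the two questions we address.
\medskip

\noindent\textbf{The Mirzakhani function--large genus asymptotics.}
Since $\FC$ is a proper function on moduli space, some hypothesis on the surface is needed. Denote by $\thin_R(X)$ the proportion of the area of $X$ where the injectivity radius is less than $R$.

\begin{defi*}
A sequence $(X_k)$ of hyperbolic surfaces \emph{converges to the plane} if $\inf_k\sys(X_k)>0$ and if $\thin_R(X_k)\to0$ for every $R$.
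\end{defi*}

This is the uniformly discrete Benjamini--Schramm convergence of \cite{ABB}. It holds whenever the systole tends to infinity, for example for the principal congruence covers of an arithmetic surface. Our main result is that all such sequences behave in the same way.

\begin{named}{Theorem \ref{thm main}}
If $(X_k)$ converges to the plane and $X_k$ has genus $g_k$, then
\[
\FC(X_k)=\frac1{(6g_k-6)!}\left(\frac3{\pi^2}+o(1)\right)^{2g_k-2}.
\]
\end{named}

No spectral gap is assumed, and nothing is assumed about the surfaces at scales beyond the injectivity radius.
\medskip

\noindent\textbf{Counting at finite length.}
Our second result says that, at this precision, the limit defining $\FC(X)$ is reached at lengths proportional to the genus. It holds for every surface.

\begin{named}{Theorem \ref{thm finite}}
For all $\varepsilon,\eta>0$ there is $M$ such that, for every hyperbolic surface $X$ of genus $g$ with $\sys(X)\ge\varepsilon$ and every $L\ge Mg$, we have
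\[
e^{-\eta g}\le\frac{N_X(L)}{\FC(X)\,L^{6g-6}}\le e^{\eta g}.
\]
\end{named}

Together, the two theorems give an explicit count.

\begin{named}{Corollary \ref{cor count}}
If $(X_k)$ converges to the plane and $L_k/g_k\to\infty$, then
\[
N_{X_k}(L_k)=\left(\frac3{\pi^2}+o(1)\right)^{2g_k-2}\frac{L_k^{6g_k-6}}{(6g_k-6)!}.
\]
This formula, and the one in Theorem \ref{thm main}, also hold in probability when $X_k$ is a Weil--Petersson random surface of genus $g_k\to\infty$.
\end{named}

The range cannot be extended to $L_k=g_k$, since there the right side tends to $0$.
\medskip

\noindent\textbf{Curves with self-intersections.}
We can now evaluate the whole right side of \eqref{eq count}. In the language of \cite{LRST}, an essential local type $(\Sigma,\gamma_0)$ without annuli consists of a compact hyperbolic surface with boundary and a curve filling it. Let $\iota_0$ be the least number of times that an essential simple arc in $\Sigma$ meets $\gamma_0$.

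\begin{named}{Corollary \ref{cor types}}
Let $(X_k)$ converge to the plane, and let $(\Sigma,\gamma_0)$ be an essential local type without annuli. Then
\[
\lim_{L\to\infty}\frac{\#\{\gamma\text{ of local type }(\Sigma,\gamma_0):\ \ell_{X_k}(\gamma)\le L\}}{L^{6g_k-6}}
=\frac1{(6g_k-6)!}\left(\frac3{\pi^2\iota_0^3}+o(1)\right)^{2g_k-2}.
\]
The same holds, with $\iota_0=1$, for simple closed geodesics and for closed geodesics with any fixed number of self-intersections.
\end{named}

\noindent\textbf{Earlier work.}
Mirzakhani \cite{Mir08} showed that $\FC$ is continuous, proper and integrable. Arana-Herrera and Athreya \cite{AA} found its order of growth at infinity in each moduli space, with constants depending on the genus. The Weil--Petersson average of $\FC$ is known in large genus from \cite{Agg,DGZZ1,MZ}, and this is where the number $3/\pi^2$ comes from. An average gives an upper bound for most surfaces. It gives no lower bound, and no information about a specified surface.

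As for finite lengths, Eskin--Mirzakhani--Mohammadi \cite{EMM} obtained a power saving error term for simple curves on a fixed surface, and Parlier \cite{Par} has recently given explicit upper bounds. On random surfaces, Wu and Xue \cite{WX} counted simple closed geodesics of length well below $\sqrt g$. We know of no published determination of the exponential rate of $\FC(X)$ for random surfaces, or along any explicit sequence of growing genus.
\medskip

\noindent\textbf{Why the constant is universal.}
Fix a generic foliation on $X$. A curve, made transverse to it, has a homology class in the orientation double cover. Crossings can be smoothed without changing this class and without adding length. Hence the unit ball of $\ell_X$ becomes a convex body, and $\FC(X)$ is its volume. We show that this body is well approximated by the linear image of a polytope defined by local conditions. Its volume is then read off from a log-concave measure, which can be sampled by a bounded number of steps of the Langevin algorithm. Such an algorithm cannot tell a surface of large injectivity radius from one of its covers. By the theorem of Kahn and Markovic \cite{KM}, any two surfaces have almost isometric covers, so all sequences converging to the plane have the same rate. Finally, we show that such surfaces account for most of the Weil--Petersson average, which identifies the rate.

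Several of these ideas are borrowed. Our coordinates are a homological form of Thurston's shear coordinates \cite{Thu}, and their convexity is the analogue for laminations of the convexity of lengths on Teichm\"uller space \cite{BBFS,The}. Consistent smoothing of crossings appears in work of Luo \cite{Luo}. Langevin dynamics was used to study convex lattice models by Funaki and Spohn \cite{FS}, and to prove locality of Ising free energies on graphs by Montanari and Ren \cite{MR}.

\begin{rmk*}
We obtain no rate for the term $o(1)$. At finite length we count multicurves, not connected curves, and we do not treat the regime where $L/g$ stays bounded.
\end{rmk*}

\noindent\textbf{Plan of the paper.}
In Section \ref{sec background} we put a flat metric of bounded geometry on $X$ and set up coordinates. The convex body is constructed in Section \ref{sec convex}. In Section \ref{sec polytope} we approximate it by a polytope and prove Theorem \ref{thm finite}. Section \ref{sec covers} compares a surface with its covers. In Section \ref{sec asymptotics} we compute the constant and deduce the remaining statements.

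\section{Background}\label{sec background}

Fix $\varepsilon>0$ and a surface $X=\Gamma\backslash\BH^2$ of genus $g$ with $\sys(X)\ge\varepsilon$. We put
\[
m=2g-2,\qquad n=6g-6,\qquad Z(X)=n!\,\FC(X)=\int e^{-\ell_X}\,d\FM .
\]
A \emph{simple multicurve} is an isotopy class of embedded $1$-manifolds with essential components. Parallel components are allowed, and so is the empty set. The letter $C$ denotes positive constants which depend only on $\varepsilon$ and may change from line to line. Further dependence is indicated by subscripts. No constant depends on the genus.

\subsection{A flat metric of bounded geometry}
Pointwise norms of quadratic differentials are taken in the hyperbolic metric.

\begin{lem}\label{lem differential}
There is a holomorphic quadratic differential $\varphi$ on $X$, with simple zeros and no horizontal saddle connection, such that $|\varphi|\le C$ everywhere and every ball of radius $C$ contains a point where $|\varphi|\ge1/C$.
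\end{lem}

\begin{proof}
For $p\in\BH^2$ let $k_p$ be the Bergman kernel at $p$ for quadratic differentials, so that $|k_p(z)|$ is a constant multiple of $\cosh^{-4}(d(p,z)/2)$. Set $\Theta_p=\sum_{h\in\Gamma}h^*k_p$. Orbits of $\Gamma$ are $\varepsilon$-separated, so the series converges at a rate depending only on $\varepsilon$. The Petersson product of a bounded holomorphic differential with $\Theta_p$ is its value at $p$. In particular $|\Theta_p(p)|=\|\Theta_p\|_2^2$.

We claim that every unit ball contains a point $p$ with $|\Theta_p(p)|\ge1/C$. Otherwise we can pass to a geometric limit. This is a complete hyperbolic surface with injectivity radius at least $\varepsilon/2$, on which $\Theta_p=0$ for all $p$ in a ball. It then has no non-zero bounded holomorphic quadratic differential, so by the Bers embedding its Teichm\"uller space is a point. The only such surface is the thrice-punctured sphere, which has cusps. This proves the claim.

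Take a maximal $R$-separated subset of $X$, move each of its points by at most $1$ to a point $p$ as in the claim, and let $\varphi$ be the sum of the corresponding $\Theta_p$. The lifts of the chosen points have bounded density, so $|\varphi|\le C$. At a chosen point $p$, the other summands contribute at most $Ce^{-R}$. Hence $|\varphi(p)|\ge1/C$ once $R$ is large in terms of $\varepsilon$. A small perturbation makes the zeros simple, and a generic rotation removes the horizontal saddle connections.
\end{proof}

Fix such a $\varphi$. On a finite cover of $X$ we will always use its pull-back, which satisfies Lemma \ref{lem differential} with the same constant.

The lifts to $\BH^2$ of the differentials in Lemma \ref{lem differential} form a normal family, invariant under isometries, whose closure does not contain $0$. So a unit ball contains at most $C$ zeros, and a path of diameter at least $1$ has flat length at least $1/C$. The flat and hyperbolic metrics on $\BH^2$ are therefore uniformly quasi-isometric. In particular the flat metric is uniformly Gromov hyperbolic and contains no large Euclidean disc. Thus every ball of radius $C$ contains a zero.

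Choose a Delaunay triangulation of the flat surface. Its vertices are the $2m$ zeros, and its edges are saddle connections. Let $E$ and $F$ be its sets of edges and faces, so that $|E|=9m$ and $|F|=6m$. By the above, cells have diameter at most $C$ and a unit ball meets at most $C$ of them.

Straightening the horizontal leaves of $\varphi$ gives a minimal geodesic lamination $\mu$. It has area zero, and its complement in $\BH^2$ consists of ideal triangles, one for each zero. We use the same letter $P$ for a zero in $\BH^2$ and for its triangle. The three horizontal prongs at $P$ bound three \emph{sectors}, which correspond to the sides of the triangle. Any two prongs form a flat geodesic, so the center of the triangle is within distance $C$ of the zero. The leaf space $\CT$ of the horizontal foliation of $\BH^2$ is an $\BR$-tree on which $\Gamma$ acts freely. It is also the tree dual to $\mu$. Its branch points are the zeros, and each has valence $3$.

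\subsection{Arcs and their classes}
Let $\hat X\to X$ be the double cover, branched at the zeros, on which $\varphi$ is the square of a $1$-form $\omega$. Let $W$ be the anti-invariant part of $H_1(\hat X;\BR)$. It has dimension $n$.

Call a path in the flat universal cover \emph{monotone} if it projects injectively to $\CT$. Flat geodesics between zeros are monotone: saddle connections are not horizontal, and two non-horizontal directions making an angle of at least $\pi$ lie in different sectors. Suppose that a monotone path joins two zeros, or covers a closed curve in $X$. Take the full preimage in $\hat X$ of its image in $X$, and orient it so that $\operatorname{Im}\omega>0$. This is an anti-invariant cycle. Two monotone paths over the same segment of $\CT$ are homotopic along the leaves, so the class of the cycle depends only on that segment.

We obtain a class $[P,Q]=[Q,P]\in W$ for any two zeros, with $[P,P]=0$, and
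\begin{equation}\label{eq additive}
[P,R]=[P,Q]+[Q,R]\quad\text{whenever $Q$ lies on the segment of $\CT$ from $P$ to $R$.}
\end{equation}
A closed curve $\gamma$ represented by $h\in\Gamma$ has the class $[\gamma]=[P,hP]$, where $P$ is any zero on the axis of $h$ in $\CT$. The class of a multicurve is the sum of the classes of its components.

An \emph{arc} is an unordered pair $e=\{P,Q\}$ of distinct zeros, modulo $\Gamma$. Its class is $[e]=[P,Q]$, and its length $\len(e)$ is the hyperbolic distance between the centers of the two triangles. The edges in $E$ are arcs of length at most $C$. Let $\CA_T$ be the finite set of arcs of length at most $T$.

A \emph{weight} is a finitely supported real function $c$ on arcs. We extend $[\,\cdot\,]$ and $\len$ linearly to weights. Each end of an arc leaves its zero through one of the three sectors. We write $c_1(P),c_2(P),c_3(P)$ for the total weight in each sector at $P$, and $\deg_Pc$ for their sum.

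\subsection{Coordinates}
All vertices of the lifted triangulation of $\hat X$ are fixed by the involution. The anti-invariant cellular chain complex is therefore $\D:\BR^F\to\BR^E$, and $W=\BR^E/\D\BR^F$. For $x\in\BR^F$ we have $(\D x)_e=\pm x_f\pm x_{f'}$, where $f,f'$ are the faces adjacent to $e$. Going once around a zero exchanges the two sheets of $\hat X$. Hence $2x_f$ is a signed sum of the numbers $(\D x)_e$ over the edges around a vertex of $f$. This gives
\begin{equation}\label{eq gap}
C^{-1}\|x\|\le\|\D x\|\le C\|x\|.
\end{equation}
Here and below $\|\cdot\|$ is the Euclidean norm. We identify $W$ with the orthogonal complement of $\D\BR^F$, so that $w\mapsto[w]$ is the orthogonal projection $\BR^E\to W$. Volumes in $W$ are Euclidean.

The flat geodesic representing an arc $e$ stays within distance $C$ of the hyperbolic one. Pushing it into the $1$-skeleton, we obtain $a_e\in\BZ^E$ with
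\begin{equation}\label{eq push}
[a_e]=[e],\qquad\|a_e\|_1\le C(1+\len(e)).
\end{equation}
It is supported within distance $C(1+\len(e))$ of either end of $e$, and modulo $2$ it is a path joining these ends.

Let $\Lambda\subset W$ be the image of the group of those $w\in\BZ^E$ whose degree at every zero is even. It contains the class of every multicurve, and the class of every weight with even integer values. That group has index $2^{2m-1}$ in $\BZ^E$ and contains $\D\BZ^F$. If $\D x$ is integral, then the entries of $x$ are all integers or all half-odd-integers. It follows that $\Lambda$ is a lattice with
\begin{equation}\label{eq covolume}
\covol(\Lambda)=\theta\,2^{2m-1}\det(\D^{t}\D)^{-1/2}\qquad\text{for some }\theta\in\{1,2\}.
\end{equation}
Every point of $W$ is congruent modulo $\Lambda$ to some $[w]$ with $w\in[0,2]^E$.

\section{The unit ball as a convex body}\label{sec convex}

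\subsection{Smoothing crossings}
A closed piecewise geodesic curve in $X$ is an \emph{efficient polygon} if it is essential, its vertices lie off $\mu$, and each of its lifts meets each leaf of $\mu$ at most once. A lift then runs along an axis in $\CT$ without backtracking. Closed geodesics are examples. By \eqref{eq additive}, the class of an efficient polygon is $\sum_i[P_i,P_{i+1}]$, where the $P_i$ are the triangles containing its successive vertices.

\begin{lem}\label{lem smoothing}
For every finite collection of efficient polygons there is a simple multicurve with the same total class and no greater total length.
\end{lem}

\begin{proof}
Add vertices and move them slightly within their triangles, so that the collection is in general position and all crossings lie off $\mu$. This changes the length by an arbitrarily small amount.

Consider a crossing, in a triangle $P$. Suppose first that it involves two different passages through $P$. Each passage joins two different sides of $P$, and there are only three sides. So one of the two smoothings again produces two passages which each join different sides. We choose that one. If instead a single passage crosses itself, we choose the smoothing which keeps it connected. In both cases the new curves do not backtrack in $\CT$, so they are efficient polygons. Treating the crossing as a vertex shows that the total class is unchanged, and so is the length.

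After finitely many steps the collection is embedded. Its geodesic representative is no longer. Only finitely many simple multicurves have bounded length, so the initial perturbation can be ignored.
\end{proof}

\begin{lem}\label{lem injective}
A simple multicurve is determined by its class in $W$.
\end{lem}

\begin{proof}
Suppose that $[\gamma]=[\gamma']$. As there are no horizontal saddle connections, each of the two multicurves has an embedded representative which avoids the zeros and is transverse to the horizontal foliation \cite[Expos\'e 5]{FLP}. We take them transverse to each other. Let $\alpha,\alpha'$ be their preimages in $\hat X$, where the foliation is given by an area preserving flow.

Since $\alpha$ and $\alpha'$ are homologous, there is a locally constant integer function $f$ on their complement which, along the flow, jumps by $+1$ across $\alpha$ and by $-1$ across $\alpha'$. The sum of $f$ and its image under the involution is constant. So we may assume that $f$ vanishes at all branch points.

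If $f$ is not identically zero, let $D$ be a complementary region on which $f$ attains a non-zero maximum or minimum. It contains no branch point. The flow enters $D$ through one of $\alpha,\alpha'$ and leaves through the other. By the Poincar\'e--Hopf theorem, $D$ has $2\chi(D)$ corners. It is therefore a bigon or an annulus. In the first case we push $\alpha$ across $D$, keeping it embedded and transverse to the flow. In the second case, preservation of area shows that $D$ has one boundary component in $\alpha$ and one in $\alpha'$, and we discard both.

After either move there is again a function $f$ as above, vanishing at the branch points. The process ends with both curves empty. So $\alpha$ and $\alpha'$ are isotopic. Projecting to $X$ gives $2\gamma=2\gamma'$.
\end{proof}

Let $K(L)\subset W$ be the closure of the set of points $t[\gamma]$, where $\gamma$ is a simple multicurve, $t\ge0$ and $t\,\ell_X(\gamma)\le L$. Clearly $K(L)=L\cdot K(1)$. Lemma \ref{lem smoothing}, applied after clearing denominators, shows that $K(1)$ is convex. Put
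\[
H(\sigma)=\inf\{L:\ \sigma\in K(L)\}\in[0,\infty].
\]
The function $H$ is homogeneous and subadditive, and $\int_We^{-H}=n!\vol K(1)$.

\subsection{Balanced weights}
A weight $c$ is \emph{balanced} if $c\ge0$ and $2c_i(P)\le\deg_Pc$ for all $P$ and $i$. Suppose that $c$ is balanced and integral, with even degrees. At each zero we can then pair up the ends of the arcs so that paired ends lie in different sectors. Joining the centers of the triangles by geodesic segments produces efficient polygons. By Lemma \ref{lem smoothing},
\begin{equation}\label{eq realize}
\text{there is a simple multicurve $\gamma$ with $[\gamma]=[c]$ and $\ell_X(\gamma)\le\len(c)$.}
\end{equation}
Rational weights are dense among balanced weights with given support. Hence $H([c])\le\len(c)$ for every balanced $c$.

The next lemma says that a weight of small degree can be balanced at small cost.

\begin{lem}\label{lem reservoir}
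There is a weight $b\ge0$, with even integer values and $\len(b)\le Cn$, which has the following property. If $c\ge0$ is a weight with all degrees at most $t$, and $w\in\BR^E$ satisfies $\|w\|_\infty\le t$, then $c+w+tb$ is balanced. In particular,
\begin{equation}\label{eq balance}
H\big([c]+[w]+t[b]\big)\le\len(c)+Ctn.
\end{equation}
\end{lem}

\begin{proof}
Consider the inscribed discs of the triangles of $\mu$. For two triangles $P,Q$, let $b'(P,Q)$ be the Liouville measure of the set of geodesics which meet their discs, and no other disc in between.

Every point of $\BH^2$ is within distance $C$ of one of the discs. So, seen from any point, every interval of directions of size $e^{-r}$ contains a subinterval of comparable size whose rays hit a disc at a time between $r$ and $r+C$. The proportion of rays which avoid all discs during the time interval $[1,r]$ therefore tends to $0$ as $r\to\infty$, at a rate depending only on $\varepsilon$.

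It follows that $b'_i(P)$ is the measure of the set of geodesics which meet the disc of $P$ and its $i$-th side. By symmetry this is a universal constant $\kappa>0$. It also follows that, after deleting the arcs longer than some $C$, all sector sums lie in $[0.9\kappa,\kappa]$. Then $\deg_Pb'-2b'_i(P)\ge0.8\kappa$.

Multiply $b'$ by a large constant, round up to even integers, and add $2$ on each edge of $E$. At most $C$ of the arcs involved end at any given zero. So, if the constant is large enough, the resulting weight $b$ satisfies $\deg_Pb-2b_i(P)\ge1+d$, where $d$ is the largest valence of the triangulation. This implies the statement.
\end{proof}

\section{Approximation by a polytope}\label{sec polytope}

For $0<\delta<1$, and $T$ large enough that $E\subset\CA_T$, define
\[
\CP=\{c\in\BR_{\ge0}^{\CA_T}:\ \deg_Pc\le\delta\text{ for all }P\},\qquad
Q=\{[c]:\ c\in\CP,\ \len(c)\le(1+\delta)n\}.
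\]
By \eqref{eq balance}, a translate of $Q$ lies in $K((1+C\delta)n)$. We now prove a converse.

\begin{prop}\label{prop cover}
For every $\delta$ there is $T$, depending only on $\varepsilon$ and $\delta$, such that $K(n)$ is covered by at most $e^{\delta n}$ translates of $Q$. In particular $\vol Q\ge e^{-\delta n}\vol K(n)$.
\end{prop}

\begin{proof}
As $Q$ is compact, it suffices to cover the points $t[\gamma]$, where $\gamma$ is a simple multicurve and $t\,\ell_X(\gamma)\le n$.
\smallskip

\noindent\emph{Step 1: cutting $\gamma$ into arcs.}
Take a component $\gamma_1$ of $\gamma$, of length $\ell_1$, and parametrize a lift of its geodesic by arclength. Almost every point $x$ of the lift lies in a triangle $P(x)$. The lift enters $P(x)$ through one side and leaves through another. Let $l(x)$ be the one nearer to $x$. Then $d(x,l(x))\le1$. Along the lift, the distance to the entry side increases and the distance to the exit side decreases. So the sides $l(x)$ occur in weakly increasing order.

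Choose, measurably and periodically, triangles $A(x)$ behind $l(x)$ and $B(x)$ ahead of $l(x)$, with centers within distance $C$ of $x$. For $x\le x'$ the points $A(x),P(x),P(x'),B(x')$ lie in this order on a segment of $\CT$. By \eqref{eq additive},
\[
[A(x),B(x')]-[A(x'),B(x')]=[A(x),P(x)]+[P(x),P(x')]-[A(x'),P(x')].
\]
The right side has the form $\Phi(x')-\Phi(x)$, where $\Phi$ is locally bounded and $\Phi(x+\ell_1)=\Phi(x)+[\gamma_1]$. For any $S\ge1$ we may take $x'=x+S$ and integrate over a period:
\[
[\gamma_1]=\frac1S\int_0^{\ell_1}\big([A(x),B(x+S)]-[A(x),B(x)]\big)\,dx.
\]
Summing over the components and multiplying by $t$ gives
\begin{equation}\label{eq cut}
t[\gamma]=[c]-[c^0].
\end{equation}
Here $c$ and $c^0$ are non-negative weights of total mass at most $n/S$, supported on $\CA_{S+C}$ and $\CA_C$ respectively. In particular $\len(c)\le(1+C/S)n$.

For a zero $P$, let $\rho(P)$ be $t$ times the length of the part of the full preimage of $\gamma$ in $\BH^2$ which lies within distance $C$ of the center of $P$. Summing over the zeros of $X$, we have
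\[
\sum_P\rho(P)\le Cn,\qquad\text{and}\qquad\deg_Pc\le2\rho(P)/S\ \text{ for each }P.
\]

\noindent\emph{Step 2: discarding the crowded places.}
Let $\delta'=\delta/C$, and let $J$ be a large integer. Define
\[
M_1=J,\qquad S_j=2M_j/\delta',\qquad M_{j+1}=Je^{C_1S_j},
\]
where $C_1$ is a large constant depending only on $\varepsilon$. For some $j\le J$, the sum of $\rho(P)$ over the zeros with $M_j<\rho(P)\le M_{j+1}$ is at most $Cn/J$. Apply Step 1 with $S=S_j$, and write $c=c^1+c^2+c^3$ as follows:
\begin{itemize}
\item $c^1$ is the part on arcs with $\rho\le M_j$ at both ends;
\item $c^3$ is the part on arcs with $\rho>M_{j+1}$ at some end;
\item $c^2$ is the rest.
\end{itemize}
All degrees of $c^1$ are at most $\delta'$. We convert the other weights into vectors in $\BR^E$ by \eqref{eq push}. The weight $c^2$ has mass at most $Cn/(JS)$, so its vector has $\ell^1$-norm at most $Cn/J$. The same bound holds for $c^0$, since $S\ge J$. The vector of $c^3$ has $\ell^1$-norm at most $Cn$. It is supported within distance $CS$ of at most $Cn/M_{j+1}$ zeros, hence on at most $Cn/J$ edges. Altogether,
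\[
t[\gamma]=[c^1]+[w],\qquad\|w\|_1\le Cn,\qquad\#\{e:\ |w_e|\ge\delta'\}\le\frac{Cn}{J\delta'}.
\]

\noindent\emph{Step 3: rounding.}
Round $w$ toward zero to $\bar w\in\delta'\BZ^E$. This vector has $\ell^1$-norm at most $Cn$ and at most $Cn/(J\delta')$ non-zero entries. If $J$ is large in terms of $\varepsilon$ and $\delta$, there are at most $e^{\delta n}$ such vectors.

Put $T=S_J+C$. The weight $c^1+(w-\bar w)+\delta'\mathbf 1_E$ is non-negative and supported on $\CA_T$. Its degrees are at most $C\delta'$ and its length is at most $(1+C/J+C\delta')n$. With our choices of $\delta'$ and $J$, its class lies in $Q$. Hence $t[\gamma]\in Q+[\bar w-\delta'\mathbf 1_E]$.
\end{proof}

We can now compare lattice points with volume.

\begin{thm}\label{thm finite}
For all $\varepsilon,\eta>0$ there is $M$ such that, for every hyperbolic surface $X$ of genus $g$ with $\sys(X)\ge\varepsilon$ and every $L\ge Mg$, we have
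\[
e^{-\eta g}\le\frac{N_X(L)}{\FC(X)\,L^{6g-6}}\le e^{\eta g}.
\]
Moreover $\FC(X)=\vol K(1)/\covol(\Lambda)$.
\end{thm}

\begin{proof}
Put $v=\vol K(1)/\covol(\Lambda)$. Choose a measurable fundamental domain $\mathcal F$ for $\Lambda$ consisting of points $[w]$ with $w\in[0,2]^E$.

By Lemma \ref{lem injective}, the sets $[\gamma]+\mathcal F+2[b]$ are disjoint for distinct simple multicurves $\gamma$. If $\ell_X(\gamma)\le L$, they lie in $K(L+Cn)$ by \eqref{eq balance}. Thus
\begin{equation}\label{eq upper}
N_X(L)\le v\,(L+Cn)^n.
\end{equation}

For the lower bound fix $\delta$, take $T$ from Proposition \ref{prop cover}, and let $u>0$. By averaging, there is $[w_0]\in\mathcal F$ such that $uQ+[w_0]$ contains at least
\[
\vol(uQ)/\covol(\Lambda)\ge e^{-\delta n}v\,(un)^n
\]
points of $\Lambda$. Let $\sigma=[uc]+[w_0]$ be one of them, with $c\in\CP$ and $\len(c)\le(1+\delta)n$. Round $uc$ down to a weight $c'$ with even integer values. By \eqref{eq push}, we have $\sigma-[c']=[w]$ with $\|w\|_\infty\le C_T$.

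Since $[w]\in\Lambda$, there is $x\in\BR^F$ such that $w+\D x$ is integral with even degrees. Subtracting an integer vector from $x$ preserves this, so we may take $x\in[0,1]^F$. Then $w'=w+\D x$ still satisfies $\|w'\|_\infty\le C_T$.

Let $s=\lceil u\delta+C_T\rceil$. By Lemma \ref{lem reservoir}, the weight $c'+w'+sb$ is balanced. It is integral and has even degrees. By \eqref{eq realize}, the point $\sigma+s[b]$ is the class of a simple multicurve of length at most $(1+C\delta)un+C_Tn$. As $s$ does not depend on $\sigma$, we get
\begin{equation}\label{eq lower}
N_X\big((1+C\delta)un+C_Tn\big)\ge e^{-\delta n}v\,(un)^n.
\end{equation}
Letting first $L,u\to\infty$ and then $\delta\to0$ in \eqref{eq upper} and \eqref{eq lower} gives $\FC(X)=v$. The same two inequalities, with $\delta$ small in terms of $\varepsilon$ and $\eta$, then give the first assertion.
\end{proof}

Combining this with \eqref{eq covolume}, we obtain
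\begin{equation}\label{eq log Z}
\log Z(X)=\log\int_We^{-H}+\frac12\log\det(\D^t\D)-2m\log2+O(1).
\end{equation}

We also record a crude bound. By \eqref{eq cut} with $S=1$, the body $K(n)$ lies in the projection of an $\ell^1$-ball of radius $Cn$ in $\BR^E$. That ball is covered by $C^n$ unit cubes. Each cube projects into a ball of radius $\sqrt{3n}$ in $W$, which has volume at most $C^n$. Using \eqref{eq gap} and \eqref{eq covolume}, we conclude that
\begin{equation}\label{eq crude}
Z(X)\le C^m.
\end{equation}

\section{Passing to covers}\label{sec covers}

The aim of this section is the following comparison. We write $m_Y=|\chi(Y)|$ and $n_Y=3m_Y$.

\begin{prop}\label{prop covers}
For all $\varepsilon,\eta>0$ there is $R$ with the following property. If $\sys(X)\ge\varepsilon$ and $\thin_R(X)\le1/R$, then every finite cover $Y$ of $X$ satisfies
\[
\left|\frac{\log Z(Y)}{m_Y}-\frac{\log Z(X)}{m_X}\right|\le\eta.
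\]
\end{prop}

\subsection{A uniformly convex model}
Fix $\delta$, take $T$ from Proposition \ref{prop cover}, and let $\beta\ge1$. For $\sigma\in W$ and $c\in\BR^{\CA_T}$ define
\begin{align*}
\Pi(\sigma,c)&=\|\sigma-[c]\|^2+\sum_e(c_e)_-^2+\sum_P(\deg_Pc-\delta)_+^2,\\
V(\sigma,c)&=\len(c)+\beta\,\Pi(\sigma,c)+\beta^{-1}\big(\|\sigma\|^2+\|c\|^2\big),
\end{align*}
where the subscripts $\pm$ denote positive and negative parts. The function $V$ is strongly convex. Put $U(\sigma)=\min_cV(\sigma,c)$, and let $c(\sigma)$ be the minimizer.

\begin{lem}\label{lem model}
If $\beta$ is large enough in terms of $\varepsilon$ and $\delta$, then
\[
\left|\log\int_We^{-U}-\log\int_We^{-H}\right|\le C\delta n+\log(en).
\]
\end{lem}

\begin{proof}
On $Q$ we have $U\le(1+\delta)n+C_Tn/\beta\le(1+2\delta)n$. Proposition \ref{prop cover} and the inequality $n!\le en(n/e)^n$ give
\[
\int e^{-U}\ge e^{-(1+3\delta)n}\,n^n\vol K(1)\ge\frac{e^{-3\delta n}}{en}\int e^{-H}.
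\]

For the other inequality, fix $\sigma$ and put $c=c(\sigma)$ and $\Pi=\Pi(\sigma,c)$. Let $c^+$ be the positive part of $c$. Define $c'\in\CP$ by multiplying each $c^+_e$ by the smaller of the two numbers $\min(1,\delta/\deg_Pc^+)$ at the ends $P$ of $e$. Then $c_e^+-c'_e\le\max_P(\deg_Pc^+-\delta)_+$, the maximum being over these two ends. It follows that $\|c-c'\|^2\le C_T\Pi$.

Put $w=\sigma-[c']\in W\subset\BR^E$. We get $\|w\|^2\le C_T\Pi$, and also
\[
\len(c')\le\len(c)+C_T\sqrt{n\Pi}\le\len(c)+\delta n+C_{T,\delta}\Pi.
\]
Hence $U(\sigma)\ge\len(c')-\delta n+\beta'\|w\|^2$, where $\beta'$ depends only on $\varepsilon,\delta,\beta$ and tends to infinity with $\beta$.

Round $w$ toward zero to $\bar w\in\delta\BZ^E$. Applying \eqref{eq balance} to $c'$ and $w-\bar w$ gives
\[
H\big(\sigma-[\bar w]+\delta[b]\big)\le\len(c')+C\delta n.
\]
Therefore, for every $\sigma$,
\[
e^{-U(\sigma)}\le e^{C\delta n}\sum_{\bar w\in\delta\BZ^E}e^{-\beta'\|\bar w\|^2}\,e^{-H(\sigma-[\bar w]+\delta[b])}.
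\]
Integrate over $\sigma$. It remains to note that $\big(\sum_{k\in\BZ}e^{-\beta'\delta^2k^2}\big)^{3n}\le e^{\delta n}$ for large $\beta'$.
\end{proof}

Fix such a $\beta$. On a finite cover $Y$ we pull back $\varphi$, the triangulation, the map $\D$ and the vectors $a_e$. This defines $W_Y$ and $U_Y$, and everything proved so far holds on $Y$ with the same constants.

\subsection{Local rules}
We consider vectors indexed by the edges, the faces, or the arcs in $\CA_T$. A \emph{local rule of size $r$} is a $\Gamma$-equivariant map between such vectors on $\BH^2$ with two properties. Each output coordinate is an $r$-Lipschitz function of the input coordinates within distance $r$, and it is bounded by $r$ when the input is $0$. A local rule acts on the vectors of every finite cover $Y$, including $X$ itself.

Call a family of maps $G_Y$, one for each finite cover, \emph{almost local} if it is uniformly Lipschitz and, for every $\zeta>0$, there is a local rule $\Psi$ with
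\[
\|G_Y(z)-\Psi(z)\|\le\zeta\,(\sqrt{n_Y}+\|z\|)\qquad\text{for all $Y$ and $z$.}
\]
We require the Lipschitz constant, and the size of $\Psi$ for given $\zeta$, to be bounded independently of $X$. Linear combinations and compositions of almost local families are almost local. So is a uniformly Lipschitz family which is approximated, in the sense just displayed, by almost local ones.

Here are the two examples we need. By \eqref{eq gap}, the projection $\BR^E\to W$ is the limit of $(1-\D\D^t/C)^k$ in operator norm, at a uniform rate. So it is almost local. Maps defined on $W$ are extended to $\BR^E$ by composing with this projection.

It follows that the gradient of $V$ in the variable $c$ is almost local. Since $V(\sigma,\cdot)$ is uniformly strongly convex with uniformly Lipschitz gradient, the minimizer $c(\sigma)$ is uniformly Lipschitz in $\sigma$, and has norm $O(\sqrt{n_Y}+\|\sigma\|)$. Gradient descent started at $0$ converges to it at a uniform geometric rate. Thus $\sigma\mapsto c(\sigma)$ is almost local, and so is
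\[
\nabla U(\sigma)=2\beta\big(\sigma-[c(\sigma)]\big)+2\sigma/\beta.
\]

We will use the following estimate for the Langevin algorithm \cite[Theorem 1]{DK}. Let $f$ be an $a$-strongly convex function on a Euclidean space of dimension $n$, with $A$-Lipschitz gradient. Let $\nu$ be the probability measure proportional to $e^{-f}$. For $0<h\le2/(a+A)$, let $\nu_k$ be the law of the $k$-th term of
\begin{equation}\label{eq langevin}
\sigma_{k+1}=\sigma_k-h\nabla f(\sigma_k)+\sqrt{2h}\,\xi_k,
\end{equation}
where the $\xi_k$ are independent standard Gaussian vectors. Then the quadratic Wasserstein distance satisfies
\begin{equation}\label{eq wasserstein}
d_2(\nu_k,\nu)\le(1-ah)^k\,d_2(\nu_0,\nu)+1.65\,(A/a)\sqrt{hn}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop covers}]
Choose $\delta$ so small that the term $C\delta n$ in Lemma \ref{lem model} is at most $\eta m/10$. This fixes $T$ and $\beta$. If $R$ is large, the hypothesis on $X$ forces $n$ to be large. By \eqref{eq log Z} and Lemma \ref{lem model}, it then suffices to show that the two quantities
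\[
\frac1{n_Y}\log\det(\D^t\D)\qquad\text{and}\qquad\frac1{n_Y}\log\int_{W_Y}e^{-U_Y}
\]
are within $o(1)$ of their values for $X$ as $R\to\infty$, uniformly in $X$ and $Y$. In the rest of the proof, implied constants may depend on $\varepsilon$ and $\eta$.

For fixed $r$, call a zero of $Y$ \emph{good} if the ball of radius $r$ about its image embeds in $X$. The proportion of zeros which are not good is the same in $Y$ as in $X$. It is at most $C\thin_{r+1}(X)$, which tends to $0$ as $R\to\infty$.

By \eqref{eq gap}, the logarithm is uniformly approximated by a fixed polynomial on the spectrum of $\D^t\D$. The diagonal entries of a polynomial in $\D^t\D$ are bounded. Near a good zero, with $r$ large in terms of the degree, they are the same in $Y$ as in $X$. Taking traces settles the first quantity.

For the second, put $U_t=tU_Y+(1-t)\pi\|\sigma\|^2$, and let $\BE_t$ be the expectation for the probability measure on $W_Y$ proportional to $e^{-U_t}$. Since $\int e^{-U_0}=1$, differentiation in $t$ gives
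\begin{equation}\label{eq integration}
\log\int_{W_Y}e^{-U_Y}=-\int_0^1\BE_t\big(U_Y(\sigma)-\pi\|\sigma\|^2\big)\,dt.
\end{equation}
The function $U_Y$ is $2/\beta$-strongly convex, being a partial minimum of $V$. So the $U_t$ are strongly convex with Lipschitz gradient, uniformly in $t$, $X$ and $Y$. Also $\|\nabla U_t(0)\|=O(\sqrt{n_Y})$, and hence $\BE_t\|\sigma\|^2=O(n_Y)$.

Fix $\zeta>0$. Run \eqref{eq langevin} for $f=U_t$ from $\sigma_0=0$, taking for $\xi_k$ the projection to $W_Y$ of a standard Gaussian vector indexed by the edges. By \eqref{eq wasserstein}, there are $h$ and $k$, independent of $t,X,Y$, for which the error is at most $\zeta\sqrt{n_Y}$. The result of these $k$ steps is an almost local function of the Gaussian vectors. Consequently there is a local rule $\Psi_t$, of size bounded in terms of $\varepsilon,\eta,\zeta$, and for each $Y$ a coupling, such that
\[
\BE\,\big\|\big(\sigma,c(\sigma),[c(\sigma)]\big)-\Psi_t(\xi)\big\|^2=O(\zeta^2n_Y).
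\]
Here $\sigma$ has density proportional to $e^{-U_t}$, and $\xi$ is a collection of $k$ independent standard Gaussian variables on each edge of $Y$.

Write $U_Y(\sigma)-\pi\|\sigma\|^2=G(z)$ with $z=(\sigma,c(\sigma),[c(\sigma)])$, using the formula for $V$. Then $G$ is a sum, over the zeros, of terms which depend only on nearby coordinates of $z$ and grow at most quadratically. Moreover,
\[
|G(z)-G(z')|=O\big(\|z-z'\|\,(\sqrt{n_Y}+\|z\|+\|z'\|)\big).
\]
By the Cauchy--Schwarz inequality, the integrand in \eqref{eq integration} is $\BE\,G(\Psi_t(\xi))+O(\zeta n_Y)$.

Each zero contributes to $\BE\,G(\Psi_t(\xi))$ an amount bounded in terms of $\varepsilon,\eta,\zeta$. Take $r$ large compared with $T$ and the size of $\Psi_t$. Then a good zero of $Y$ contributes exactly as much as its image in $X$, because on both surfaces the Gaussian variables involved are distinct, hence independent. So the normalized integrands for $Y$ and $X$ differ by $O(\zeta)+o(1)$ as $R\to\infty$, uniformly in $t$. Since $\zeta$ was arbitrary, the proof is complete.
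\end{proof}

\section{Large genus asymptotics}\label{sec asymptotics}

\subsection{Existence of a universal rate}

\begin{prop}\label{prop universal}
There is a real number $f$ such that $\log Z(X_k)/m_{X_k}\to f$ for every sequence $(X_k)$ which converges to the plane.
\end{prop}

\begin{proof}
Let $(X_k)$ and $(X'_k)$ converge to the plane. Kahn and Markovic \cite{KM} proved that, for every $\kappa>1$, any two closed hyperbolic surfaces have finite covers which are $\kappa$-quasiconformally homeomorphic. Let $Y_k$ and $Y'_k$ be such covers of $X_k$ and $X_k'$, with $\kappa=1+1/k$. By Wolpert's lemma \cite{Wol}, the lengths of corresponding closed geodesics differ by a factor of at most $\kappa$. Hence
\[
|\log Z(Y_k)-\log Z(Y_k')|\le n_{Y_k}/k.
\]
Two applications of Proposition \ref{prop covers} give
\[
\frac{\log Z(X_k)}{m_{X_k}}-\frac{\log Z(X'_k)}{m_{X'_k}}\longrightarrow0.
\]
Applied to pairs of subsequences of one sequence, this shows that $\log Z(X_k)/m_{X_k}$ is Cauchy. It also shows that the limit does not depend on the sequence.
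\end{proof}

\subsection{The Weil--Petersson average}
Let $V_g$ be the Weil--Petersson volume of the moduli space $\CM_g$. Write $\BP$ and $\BE$ for the corresponding probability and expectation, and put $b_g=\int_{\CM_g}\FC(X)\,dX$. By \cite{DGZZ1}, the Masur--Veech volume of the principal stratum $\mathcal Q_g$ of quadratic differentials is
\[
\operatorname{Vol}\mathcal Q_g=2(6g-6)\,(4g-4)!\,2^{4g-3}\,b_g.
\]
Aggarwal \cite{Agg} proved that $\operatorname{Vol}\mathcal Q_g\sim\frac4\pi(8/3)^{4g-4}$. Mirzakhani and Zograf \cite{MZ} proved that $V_g$ is asymptotic to a constant times $g^{-1/2}(2g-3)!\,(4\pi^2)^{2g-3}$. Stirling's formula now gives
\begin{equation}\label{eq mean}
\BE Z=\frac{n!\,b_g}{V_g}=e^{o(m)}\,\frac{(3m)!}{(2m)!\,m!}\left(\frac{16}{9}\cdot\frac1{4\pi^2}\right)^m=\left(\frac3{\pi^2}+o(1)\right)^m.
\end{equation}

To identify $f$, we must rule out that this average comes from exceptional surfaces. Let $\BP^*$ be the probability measure on $\CM_g$ with density $Z/\BE Z$ with respect to $\BP$.

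\begin{lem}\label{lem systole}
We have $\BP^*(\sys(X)<\varepsilon)=O(\varepsilon)$ as $\varepsilon\to0$, uniformly for large $g$.
\end{lem}

\begin{proof}
The measure $\BP^*$ is the law of $X$ when the pair $(X,\lambda)$, modulo mapping classes, has density proportional to $e^{-\ell_X(\lambda)}\,dX\,d\FM(\lambda)$. Almost surely $\lambda$ is maximal.

Following Mirzakhani \cite{MirEq}, associate to $(X,\lambda)$ the quadratic differential whose horizontal foliation is $\lambda$ and whose vertical foliation is the horocyclic foliation of $X$ along $\lambda$. The flat surface is obtained by collapsing, in each complementary triangle, the horocyclic segments in the spikes and the central region. Horizontal distance is hyperbolic length along the leaves, and the area is $\ell_X(\lambda)$. Mirzakhani proved that this correspondence takes $dX\,d\FM$ to a multiple of the Masur--Veech measure. So our flat surface has density proportional to $e^{-\mathrm{area}}$ in period coordinates.

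Suppose that $X$ has a closed geodesic $\gamma$ of small length $\ell<\varepsilon$. It crosses the triangles of $\lambda$ in segments of length at most $\ell$. These segments lie in the spikes, at distance more than $2$ from the central regions. The image of $\gamma$ in the flat surface therefore crosses the horizontal leaves monotonically, has horizontal variation at most $\varepsilon$, and is at horizontal distance at least $2$ from the zeros. So it lies in a flat cylinder of horizontal width at least $1$. The holonomy $(x,y)$ of this cylinder and its area $a$ satisfy
\begin{equation}\label{eq cylinder}
|x|\le\varepsilon,\qquad a\ge|y|.
\end{equation}

We compute the expected number of such cylinders. Changing the height and the twist of a marked cylinder is a translation in period coordinates. Hence, given its holonomy, its area is exponentially distributed with mean $1$. By the Siegel--Veech formula \cite{EM}, the holonomies of cylinders, weighted by area, have intensity $c_{\mathrm{area}}(\mathcal Q_g)\,dx\,dy$, up to a universal factor. This formula is invariant under rescaling the surface, so it also holds for our random area. The triples $(x,y,a)$ thus have intensity proportional to $c_{\mathrm{area}}(\mathcal Q_g)\,e^{-a}\,dx\,dy\,da$.

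The expected number of cylinders satisfying \eqref{eq cylinder} is therefore $O(\varepsilon\,c_{\mathrm{area}}(\mathcal Q_g))$. Finally, $c_{\mathrm{area}}(\mathcal Q_g)\to1/4$ by \cite{Agg}.
\end{proof}

\begin{lem}\label{lem thin}
For all $\varepsilon,R,\zeta>0$, the event $\{\sys(X)\ge\varepsilon,\ \thin_R(X)\ge\zeta\}$ has probability tending to $0$ as $g\to\infty$, for both $\BP$ and $\BP^*$.
\end{lem}

\begin{proof}
By \eqref{eq crude} and \eqref{eq mean}, the density of $\BP^*$ on this event is at most $C^m$. It is enough to show that its $\BP$-probability decays faster than exponentially in $m$.

At a point with injectivity radius less than $R$, the shortest essential loop is simple. Its geodesic representative has length between $\varepsilon$ and $2R$, and so lies within distance $C_R$ of the point. On our event we can find $k\ge m/C_{R,\zeta}$ such points at mutual distances greater than $2C_R$, where $k$ depends only on $m,\varepsilon,R,\zeta$. This gives $k$ disjoint simple closed geodesics of length at most $2R$.

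We bound the expected number of such collections using Mirzakhani's integration formula, together with the estimates
\[
V_{g',n'}(x_1,\dots,x_{n'})\le e^{\sum x_i/2}\,V_{g',n'},\qquad V_{g',n'}\le C^{2g'-2+n'}(2g'-3+n')!
\]
for Weil--Petersson volumes, which follow from \cite{Mir13}. Summing over the ways of gluing $v$ complementary pieces, the expectation is at most
\[
\frac{C_R^m}{V_g}\sum_{v\ge1}\frac{(2k-1)!!}{v!}\sum_{(g_i,n_i)}\prod_{i=1}^v\frac{(2g_i-3+n_i)!}{n_i!}.
\]
The inner sum is over hyperbolic types $(g_i,n_i)$ with $\sum n_i=2k$ and $\sum(2g_i-2+n_i)=m$. In total there are at most $C^m$ terms.

Let $v_0$ be the number of pieces of genus $0$, so that $v_0\le v$ and $3v_0\le2k$. The product is at most $C^m\prod_i((2g_i-2)_+)!$, and
\[
\sum_i(2g_i-2)_+=m-2k+2v_0.
\]
For $0\le j\le3m$ we have $j!=m^je^{O(m)}$. Each term is thus at most
\[
C^m\,m^{k-v+m-2k+2v_0}\le C^m\,m^{m-k/3}.
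\]
Since $V_g\ge C^{-m}m^m$, the expectation is at most $C_R^m\,m^{-k/3}$, as required.
\end{proof}

\subsection{Proofs of the main results}

\begin{thm}\label{thm main}
If $(X_k)$ converges to the plane and $X_k$ has genus $g_k$, then
\[
\FC(X_k)=\frac1{(6g_k-6)!}\left(\frac3{\pi^2}+o(1)\right)^{2g_k-2}.
\]
\end{thm}

\begin{proof}
We must show that $e^f=3/\pi^2$, with $f$ as in Proposition \ref{prop universal}. Fix a small $\varepsilon$. By Lemma \ref{lem systole}, Lemma \ref{lem thin} and a diagonal argument, there are numbers $R_g\to\infty$ such that the sets
\[
\Omega_g=\{X\in\CM_g:\ \sys(X)\ge\varepsilon,\ \thin_{R_g}(X)\le1/R_g\}
\]
have probability $1-O(\varepsilon)-o(1)$ for both $\BP^*$ and $\BP$. For $\BP$ we use here Mirzakhani's estimate $\BP(\sys(X)<\varepsilon)=O(\varepsilon^2)$ from \cite{Mir13}. We may assume that both probabilities are at least $1/2$ for large $g$.

Every sequence $X_g\in\Omega_g$ converges to the plane. Proposition \ref{prop universal} therefore gives $Z=e^{(f+o(1))m}$ uniformly on $\Omega_g$. Since $\BE(Z\,\mathbf 1_{\Omega_g})=\BP^*(\Omega_g)\,\BE Z$, we obtain
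\[
\tfrac12\,e^{(f-o(1))m}\le\BE Z\le2\,e^{(f+o(1))m}.
\]
Comparison with \eqref{eq mean} finishes the proof.
\end{proof}

\begin{cor}\label{cor count}
If $(X_k)$ converges to the plane and $L_k/g_k\to\infty$, then
\[
N_{X_k}(L_k)=\left(\frac3{\pi^2}+o(1)\right)^{2g_k-2}\frac{L_k^{6g_k-6}}{(6g_k-6)!}.
\]
This formula, and the one in Theorem \ref{thm main}, also hold in probability when $X_k$ is a Weil--Petersson random surface of genus $g_k\to\infty$.
\end{cor}

\begin{proof}
The first statement follows from Theorems \ref{thm finite} and \ref{thm main}. Both formulas then hold uniformly on the sets $\Omega_g$ above. These have $\BP$-probability $1-O(\varepsilon)-o(1)$, and $\varepsilon$ is arbitrary.
\end{proof}

\begin{cor}\label{cor types}
Let $(X_k)$ converge to the plane, and let $(\Sigma,\gamma_0)$ be an essential local type without annuli. Then
\[
\lim_{L\to\infty}\frac{\#\{\gamma\text{ of local type }(\Sigma,\gamma_0):\ \ell_{X_k}(\gamma)\le L\}}{L^{6g_k-6}}
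=\frac1{(6g_k-6)!}\left(\frac3{\pi^2\iota_0^3}+o(1)\right)^{2g_k-2}.
\]
The same holds, with $\iota_0=1$, for simple closed geodesics and for closed geodesics with any fixed number of self-intersections.
\end{cor}

\begin{proof}
Let $\FC_g(\mathrm{simple})$ be the total frequency of simple closed curves. The ratio $\FC_g(\mathrm{simple})/\FB_g$ is the asymptotic proportion of simple multicurves which consist of a single curve. It has order $g^{-1/2}$ by \cite{Agg,DGZZ2}. By \cite{LRST}, the total frequency of the local type is $g^{O(1)}\iota_0^{-6g}\,\FC_g(\mathrm{simple})$, and that of curves with a fixed number of self-intersections is $g^{O(1)}\FC_g(\mathrm{simple})$. Insert these estimates and Theorem \ref{thm main} into \eqref{eq count}, summed over the finitely many mapping class group orbits involved.
\end{proof}

\end{document}
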